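\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}
\newcommand{\calG}{\mathcal G}
\newcommand{\calO}{\mathcal O}
\newcommand{\calS}{\mathcal S}
\newcommand{\Kbar}{\overline K}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\tS}{\widetilde\Sigma}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
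\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{vojta}{Vojta's inequality (V)}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Serre's uniformity question for semistable abelian threefolds and fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a semistable principally polarized abelian variety over $\QQ$ of dimension $g\le 4$ with geometric endomorphism ring $\ZZ$. We deduce from Vojta's inequality, of which two proofs have just been announced, that the Galois group acts on $A[\ell]$ through all of $\GSp_{2g}(\FF_\ell)$ once $\ell$ exceeds an absolute constant. There is a similar result over number fields. The difficulty in dimensions $3$ and $4$ is that $A[\ell]$ can be an irreducible tensor product, which no isogeny detects. We treat this case by an unconditional height inequality that is uniform in the number field. Its proof uses a Kuga--Satake construction, a determinant of Siegel modular forms, and a zero estimate for Hecke orbits.
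\end{abstract}

\maketitle

\section{Introduction}

\subsection{Serre's uniformity question}

Let $A$ be a principally polarized abelian variety of dimension $g$ over a number field $K$. For each prime $\ell$, the group $\Gal_K:=\Gal(\Kbar/K)$ acts on $A[\ell]$ through a representation
\[
\rho_{A,\ell}\colon \Gal_K\to \GSp_{2g}(\FF_\ell).
\]
We call $\ell$ \defi{exceptional} for $A$ if the image does not contain $\Sp_{2g}(\FF_\ell)$. Suppose that $\End(A_{\Kbar})=\ZZ$. Serre proved that there are only finitely many exceptional primes when $g=1$ \cite{Ser72}, and later when $g$ is odd, $2$ or $6$ \cite{Ser00}. For $g=1$ he asked whether they can be bounded in terms of $K$ alone. Zywina's conjectural classification of the adelic images of elliptic curves over $\QQ$ \cite{Zyw22} assumes a sharp form of such a bound.

This month, Alp\"oge with a collaborator \cite{Alp26}, and OpenAI \cite{OAI26}, announced proofs of Vojta's conjecture; see \cite[\S1.4]{Tur26} and \cite[\S1]{BMV26} for their status. We need only the following weak consequence of that conjecture for points of bounded degree, cf.~\cite[Theorem~A]{OAI26}. Since the announcements are so recent, we say explicitly which statements depend on it.

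\begin{vojta}
Let $X$ be a smooth projective variety of general type over a number field $F$, let $h$ be a height attached to an ample class, and let $r\ge1$. There are a proper closed subset $Z\subset X$ and a constant $C$ such that
\[
h(P)\le C\,(1+\log|\disc F(P)|)
\]
for every algebraic point $P\notin Z$ with $[F(P):\QQ]\le r$.
\end{vojta}

By Northcott's theorem, (V) implies the weak Bombieri--Lang conjecture. \c{T}urca\c{s} \cite{Tur26} has shown that the latter answers Serre's question for elliptic curves, and \cite{Alp26} includes an explicit bound. The argument of \cite{Tur26} turns an exceptional prime into many abelian surfaces isogenous to $E\times E$, all defined over one field of bounded degree.

This approach cannot suffice once $g\ge3$. The image of $\rho_{A,\ell}$ may be $\GL_2\otimes\SO_3$ when $g=3$, or $\GL_2\otimes\GL_2\otimes\GL_2$ when $g=4$. These groups are absolutely irreducible, so the powers of $A$ acquire no new $\ell$-isogenies. The purpose of this paper is to rule out such images by a different method.

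\subsection{Main results}

\begin{thm}\label{T:Q}
Assume \textup{(V)}. There is an absolute constant $C$ such that
\[
\rho_{A,\ell}(\Gal_\QQ)=\GSp_{2g}(\FF_\ell)
\]
for every prime $\ell>C$ and every semistable principally polarized abelian variety $A/\QQ$ of dimension $g\le4$ with $\End(A_{\Qbar})=\ZZ$.
\end{thm}

This follows from a bound that does not require semistability. Define
\[
\Delta(A/K):=|\disc K|\cdot\prod_v Nv,
\]
where $v$ runs over the places at which $A$ has bad but potentially good reduction.

\begin{thm}\label{T:main}
Assume \textup{(V)}. Fix $d\ge1$ and $\varepsilon>0$. There is a constant $C(d,\varepsilon)$ with the following property. Let $A$ be a principally polarized abelian variety of dimension $g\le 4$ over a number field $K$ of degree at most $d$. Suppose that $\End(A_{\Kbar})=\ZZ$ and that $A$ does not have potentially good reduction everywhere. Then every exceptional prime $\ell$ of $A$ satisfies
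\[
\ell\le C(d,\varepsilon)\,\big(1+\log\Delta(A/K)\big)^{2+\varepsilon}.
\]
\end{thm}

The hypothesis on the reduction cannot be dropped when $g=4$. Mumford's fourfolds have endomorphism ring $\ZZ$ and potentially good reduction everywhere, and every large prime is exceptional for them.

\begin{cor}\label{C:K}
Assume \textup{(V)}. Fix a number field $K$ and a finite set $S$ of its places. Consider the principally polarized abelian varieties $A/K$ of dimension $g\le4$ that are semistable outside $S$ and satisfy $\End(A_{\Kbar})=\ZZ$. Apart from finitely many fourfolds with potentially good reduction everywhere, their exceptional primes are bounded in terms of $K$ and $S$.
\end{cor}

\subsection{Tensor factors}\label{SS:tensor}

Our main work is an inequality that does not use (V). A \defi{tensor factor} of $A[\ell]$ is a subalgebra $M=\End(V_1)\otimes1$ of $\End(A[\ell])$ arising from a decomposition $A[\ell]=V_1\otimes V_2$. Here $V_1$ is a symplectic plane, $V_2$ is an orthogonal space, and the Weil pairing is the product of the two forms.

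At a place $v$ of bad semistable reduction there is a monodromy operator $N_v\in\End(A[\ell])$, defined up to scalars and Galois conjugation, cf.~\S\ref{SS:monodromy}. If $M$ is normalized by $\Gal_K$, let $\calS(A,M)$ be the set of such places for which $N_v$ is a nonzero element of $M$. Write $h(A)$ for the maximum of $1$ and the stable Faltings height of $A$.

\begin{thm}\label{T:height}
Fix $g\ge3$ and $\varepsilon>0$. The following holds for all primes $\ell$ that are large in terms of $g$ and $\varepsilon$. Let $K$ be any number field, and let $A/K$ be a principally polarized abelian variety with Mumford--Tate group $\GSp_{2g}$. If $M$ is a tensor factor of $A[\ell]$ normalized by $\Gal_K$, then
\[
\frac1{[K:\QQ]}\sum_{v\in\calS(A,M)}\log Nv\ \le\ \ell^{-1/2+\varepsilon}\,h(A).
\]
\end{thm}

\begin{remark}
Our results have several limits. The constants are not effective, and we say nothing new about the conjectured bound $37$ for elliptic curves over $\QQ$. We cannot remove the dependence on $\Delta(A/K)$ from Theorem~\ref{T:main}. For $g\ge5$, the operators $N_v$ can lie in factors that Theorem~\ref{T:height} does not treat, such as the second factor of $\GL_2\otimes\SO_5$.
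\end{remark}

\subsection{Some related results}

Masser and W\"ustholz \cite{MW93} bounded the exceptional primes of an elliptic curve in terms of its height. Lombardo \cite{Lom15} obtained bounds depending on $A$ in higher dimension, and the tensor product subgroups are a main difficulty there as well. Hall \cite{Hal11} and Anni, Lemos and Siksek \cite{ALS16} work under hypotheses that put a transvection in the image. This excludes tensor products from the start. Bounds in terms of the ratio of the height to the logarithm of the conductor go back to the work of Hindry and Silverman on torsion \cite{HS88}.

We borrow several ideas. The determinant method is that of Bombieri and Pila \cite{BP89} and Heath-Brown \cite{HB02}. Embedding a varying quadratic lattice in a fixed one before applying the Kuga--Satake construction is familiar from work on K3 surfaces, for example \cite{Cha16}. Comparing upper and lower bounds for Hilbert functions is the method of Amoroso and Viada \cite{AV12}. Recognizing a subvariety from its Hecke symmetries goes back to Edixhoven and Yafaev \cite{EY03}. Lemma~\ref{L:irreducible} adapts the argument of \cite{Tur26}.

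\subsection{Overview}

In \S\ref{S:reduction}, we deduce the other results from Theorem~\ref{T:height}. This is the only section that uses (V).

In \S\ref{S:construction}, we attach to $(A,M)$ a large finite family of principally polarized abelian varieties. They are isogenous to a fixed power of $A$ and have height $O(h(A)+\log\ell)$. In \S\ref{S:zero}, we show that a positive proportion of them impose independent conditions on modular forms whose weight is a small power of $\ell$. This is where the Mumford--Tate group is used. In \S\ref{S:local}, we show that at each $v\in\calS(A,M)$ their periods lie on a few translates of a torus of small dimension. A nonzero determinant is therefore very divisible by these places, and the product formula gives Theorem~\ref{T:height} in \S\ref{S:end}.

\subsection{Notation}

We write $\calA_g(N)$ for the moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $N$ structure. We denote by $\lambda$ the Hodge line bundle on its minimal compactification. We view $\Qbar$ as a subfield of $\CC$. For a lattice $L$ and a prime $p$, we set $L_p:=L\otimes\ZZ_p$.

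\section{Reduction to the height inequality}\label{S:reduction}

In this section, $A/K$ is principally polarized of dimension $g$ and $[K:\QQ]\le d$. Implied constants, and the meaning of ``$\ell$ is large'', depend only on $g$, $d$ and $\varepsilon$.

\subsection{Two consequences of Vojta's inequality}

Brunebarbe \cite[Theorem~1.4]{Bru20} proved that if $N>12g$, then every positive-dimensional subvariety of $\calA_g(N)$ is of general type.

\begin{lemma}\label{L:Szpiro}
Assume \textup{(V)}. Then $h(A)\ll 1+\log|\disc K|+\sum_{v\text{ bad}}\log Nv$.
\end{lemma}
\begin{proof}
Fix $N>12g$. The variety $A$ gives a point of $\calA_g(N)$ over $K(A[N])$. This field has bounded degree, and it is unramified over $K$ away from $N$ and the bad places. So the logarithm of its discriminant is at most a constant times the right-hand side.

Let $Y$ be a positive-dimensional subvariety of $\calA_g(N)_{\Qbar}$. Choose a smooth projective model of $Y$ that maps to the minimal compactification. On it, the Faltings height is $O(1+h)$ for a nonnegative ample height $h$ \cite{Fal83}. By (V), the lemma holds for the points of $Y$ outside a proper closed subset. We conclude by Noetherian induction.
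\end{proof}

\begin{lemma}\label{L:irreducible}
Assume \textup{(V)}. If $\End(A_{\Kbar})=\ZZ$ and $\ell$ is large, then $\rho_{A,\ell}$ is absolutely irreducible.
\end{lemma}
\begin{proof}
Fix a prime $N>12\cdot17g$. Given Brunebarbe's theorem, the weak Bombieri--Lang conjecture bounds the number of points of $\calA_{17g}(N)$ over a number field in terms of its degree. This is \cite[Theorem~1.7]{AV96} with \cite{Abr97}, cf.~\cite[Lemma~2.2]{Tur26}. Let $U=U(g,d)$ be such a bound for $K(A[N])$.

Let $I\subseteq A^2[\ell]$ be a Galois stable subgroup and set $A':=A^2/I$. By Zarhin's trick, $(A'\times A'^\vee)^4$ has a principal polarization over $K$. Let $B$ be its product with $A$. Then $\Lambda:=\Hom(A,B)$ is a positive definite lattice of rank $17$ that represents $1$, and $T_pB=T_pA\otimes\Lambda_p$ for $p\ne\ell$.

Every lattice in the genus of $\Lambda$ has the form $u\Lambda$ for an adelic isometry $u$. Apply $1\otimes u$ to the adelic Tate module of $B$. We obtain a principally polarized $B'/K$ with $\Hom(A,B')=u\Lambda$ and $B'[N]\cong A[N]^{17}$. So the class number of $\Lambda$ is at most $U$. Only finitely many primitive definite lattices of rank $17$ have this property \cite{Pfe71}.

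Hence $\Lambda_\ell$ is unimodular for large $\ell$. The inclusion $T_\ell A\otimes\Lambda_\ell\subseteq T_\ell B$ of self-dual lattices is then an equality. Passing to the direct factor $A'$, we find that $I=A[\ell]\otimes I_0$ for a subspace $I_0\subseteq\FF_\ell^2$. Taking $I$ inside the first factor shows that $A[\ell]$ is irreducible. Taking $I$ to be a graph shows that its equivariant endomorphisms are scalar.
\end{proof}

\subsection{Monodromy at the bad places}\label{SS:monodromy}

Suppose that $A$ has bad semistable reduction at $v$. Let $X_v$ be the character group of the toric part of the reduction, and let $r_v\ge1$ be its rank. Grothendieck's monodromy pairing is a positive definite form $m_v\colon X_v\times X_v\to\ZZ$. After a choice of $\ell$-th root of unity, it defines
\[
N_v\colon A[\ell]\twoheadrightarrow X_v/\ell X_v\xrightarrow{\,m_v\,}X_v^\vee/\ell X_v^\vee\hookrightarrow A[\ell].
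\]
We have $N_v^2=0$.

\begin{lemma}\label{L:unipotent}
If $\ell$ is large, then $1+N_v$ lies in the image of $\rho_{A,\ell}$.
\end{lemma}
\begin{proof}
Let $F$ be the completed maximal unramified extension of $K_v$, with uniformizer $\pi$. Over $F$, we have $A=\widetilde A/u(X_v)$ for a semi-abelian variety $\widetilde A$. Write $u=u_1\cdot\pi^{m_v}$, where the $1$-motive defined by $u_1$ has good reduction \cite{Ray94}. Let $F_1\supseteq F(\zeta_\ell)$ be the field generated by the $\ell$-torsion of this $1$-motive. An automorphism that fixes $F_1$ and multiplies $\pi^{1/\ell}$ by $\zeta_\ell$ acts on $A[\ell]$ as $1+N_v$. So it suffices to show that $\pi^{1/\ell}\notin F_1$.

If $v\nmid\ell$, then $F_1=F$. If $v\mid\ell$, normalize the valuation so that $\ell$ has valuation $1$. The different of $F_1/F$ has valuation less than $1+1/(\ell-1)$ by Fontaine \cite{Fon85}. That of $F(\pi^{1/\ell})/F$ has valuation at least $1+(\ell-1)/(d\ell)$, which is larger.
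\end{proof}

\begin{lemma}\label{L:dJS}
If $A$ is semistable, then $\sum_{v\text{ bad}}(\det m_v)^{1/r_v}\log Nv\ll h(A)$.
\end{lemma}
\begin{proof}
The formula of de Jong and Shokrieh \cite[Theorem~A]{dJS22} writes the Faltings height as a constant plus a sum of nonnegative terms. The term at $v$ is $I_v\log Nv/[K:\QQ]$, where $I_v$ is the mean of $m_v(x,x)$ over the Voronoi cell of $X_v$. Comparing with a ball of the same volume gives $I_v\gg(\det m_v)^{1/r_v}$.
\end{proof}

\subsection{Some group theory}

\begin{lemma}\label{L:group}
There is an absolute constant $c$ with the following property. Let $g\le4$ and $\ell>c$. Let $G\subseteq\GSp_{2g}(\FF_\ell)$ be a subgroup not containing $\Sp_{2g}(\FF_\ell)$, and suppose that its subgroups of index at most $c$ are absolutely irreducible. Then there are at most three tensor factors, all normalized by a subgroup of $G$ of index at most $c$, whose union contains every $N\ne0$ with $N^2=0$ and $1+N\in G$.
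\end{lemma}
\begin{proof}
We may assume that $G$ contains the scalars. The scalars and $G\cap\Sp_{2g}(\FF_\ell)$ generate a subgroup of index at most $2$, so we need only consider a maximal subgroup of $\Sp_{2g}(\FF_\ell)$ containing this intersection.

These are listed in \cite[Chapter~8]{BHR13}. Each has a normal subgroup of bounded index that either is not absolutely irreducible or lies in a connected $\FF_\ell$-subgroup $\mathbf H$ of one of the following geometric types:
\[
\Sym^{2g-1}\SL_2\ \ (g\ge2),\qquad \SL_2\otimes\SO_3,\qquad \SL_2\otimes\SL_2\otimes\SL_2 .
\]
The last type includes $\SL_2\otimes\SO_4$. Our hypothesis puts us in the second case.

The element $1+N$ has order $\ell$, so it lies in $\mathbf H$ and $N$ lies in the Lie algebra of $\mathbf H$. Since $N^2=0$, it lies in a single simple factor, and this factor acts through copies of the standard representation of $\SL_2$. The factor is defined over $\FF_\ell$ because $N$ is. The associative algebra that it generates is a tensor factor, and it is normalized by $\mathbf H$.
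\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{T:main}]
The Mumford--Tate group of $A$ is $\GSp_{2g}$ unless $A$ is a fourfold of Mumford's type \cite{MZ99}. Such fourfolds have potentially good reduction everywhere \cite{Noo00}, so they are excluded.

Let $\ell$ be a large exceptional prime. By Lemma~\ref{L:irreducible} for fields of degree at most $cd$, Lemma~\ref{L:group} applies to the image of $\rho_{A,\ell}$. Choose an extension $K'/K$ of bounded degree such that $A_{K'}$ is semistable and $\Gal_{K'}$ normalizes the resulting tensor factors $M_i$. There are no $M_i$ if $g\le2$.

Let $v$ be a bad place of $A_{K'}$. By Lemma~\ref{L:unipotent}, either $v$ lies in some $\calS(A_{K'},M_i)$ or $N_v=0$. In the second case $\ell$ divides $m_v$, so $(\det m_v)^{1/r_v}\ge\ell$. Theorem~\ref{T:height} and Lemma~\ref{L:dJS} now give
\begin{equation}\label{E:few}
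\sum_v\log Nv\ll\ell^{-1/2+\varepsilon}h(A),
\end{equation}
where the sum is over the places of $K$ at which $A$ does not have potentially good reduction. We may assume that $\varepsilon<1/2$. By Lemma~\ref{L:Szpiro},
\[
h(A)\ll1+\log\Delta(A/K)+\ell^{-1/2+\varepsilon}h(A),
\]
and hence $h(A)\ll1+\log\Delta(A/K)$ since $\ell$ is large. The left side of \eqref{E:few} is at least $\log2$. Therefore $\ell^{1/2-\varepsilon}\ll1+\log\Delta(A/K)$, and the theorem follows after changing $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:K} and Theorem~\ref{T:Q}]
If $A$ is semistable outside $S$, then $\Delta(A/K)$ is bounded. So Theorem~\ref{T:main} gives a uniform bound unless $A$ has potentially good reduction everywhere. In that case $A$ has good reduction outside $S$, and there are finitely many such $A$ by Faltings \cite{Fal83}. Those with $g\le3$ have finitely many exceptional primes by \cite{Ser00}. When $K=\QQ$ and $S=\emptyset$ there are no such $A$ at all \cite{Fon85}. Finally, the cyclotomic character of $\Gal_\QQ$ is surjective.
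\end{proof}

\section{A Kuga--Satake construction}\label{S:construction}

Fix $g\ge3$ and an integer $n\ge10$ with $n\equiv2\pmod 8$. Let $\ell>5$ be a prime. From now on, implied constants never depend on $\ell$, $K$, $A$ or $M$.

\subsection{Quadratic lattices}

Let $L^0$ be the even unimodular lattice of signature $(n-1,1)$, and set
\[
L:=\ZZ\xi\oplus\ZZ\xi'\oplus L^0,
\]
where $\xi$ and $\xi'$ are isotropic vectors orthogonal to $L^0$ with $(\xi,\xi')=1$. Write $Q(x)=(x,x)/2$. The Clifford algebra of $L$, in which $x^2=Q(x)$, is Azumaya over $\ZZ$ and hence a matrix algebra. Its even part is
\[
C^+(L)=\End(H)\times\End(H'),
\]
where $H$ and $H'$ are lattices of rank $2s$ with $s:=2^{n/2-1}$. Since $L$ has rank $4$ modulo $8$, the canonical involution is symplectic on each factor \cite[Proposition~8.4]{KMRT98}. So it is the adjoint involution of a unimodular alternating form $\psi$ on $H$. The group $\Gamma:=\Spin(L)(\ZZ)$ acts on $H$ and preserves $\psi$.

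Let $W$ be the lattice with basis $w_1,w_2,w_3$ and quadratic form $x_1x_2-x_3^2$. We identify $C^+(W)$ with $M_2(\ZZ)$ by means of the matrix units
\[
E_{11}=w_1w_2,\qquad E_{22}=w_2w_1,\qquad E_{12}=w_1w_3,\qquad E_{21}=w_2w_3 .
\]

An \defi{$\ell$-embedding} is an injection $\iota\colon W\to L$ with torsion-free cokernel that multiplies the quadratic form by $\ell$. The orthogonal complement $\Lambda_\iota$ of its image is positive definite of rank $n-1$. The rule $ww'\mapsto\iota(w)\iota(w')/\ell$ defines a homomorphism
\[
j_\iota\colon M_2(\QQ)\to\End(H_\QQ)
\]
that respects the involutions. We may therefore write
\[
H_\QQ=\QQ^2\otimes S_\iota,\qquad \psi=\det\otimes\,\beta_\iota,
\]
where $\beta_\iota$ is a symmetric form on a space $S_\iota$ of dimension $s$. The group $\Spin(\Lambda_\iota)$ commutes with $j_\iota$ and acts on $S_\iota$ by its spin representation, which is absolutely irreducible. The group is compact over $\RR$, so $\beta_\iota$ is definite. We say that $\iota$ is \defi{positive} if $\beta_\iota$ is positive definite.

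Let $\Sigma$ be the set of $\Gamma$-orbits of positive $\ell$-embeddings. We will see in Lemma~\ref{L:classes} that it is nonempty.

\begin{lemma}\label{L:lattices}
\begin{enumerate}
\item[(i)] We have $|\Sigma|\ll\ell^{5n}$.
\item[(ii)] For a prime $p\ne\ell$, we have $H_p=\ZZ_p^2\otimes S_{\iota,p}$ for a self-dual lattice $S_{\iota,p}$ in $S_\iota\otimes\QQ_p$.
\item[(iii)] The elements of $M_2(\QQ_\ell)$ that preserve $H_\ell$ form the order $\calO:=\ZZ_\ell+\ell M_2(\ZZ_\ell)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The lattice $\Lambda_\iota$ has determinant $2\ell^3$. Counting Minkowski reduced Gram matrices shows that there are $O(\ell^{3n+6})$ possibilities for it. There are $O(\ell^9)$ ways to glue it to $\iota(W)$, and the image of $\Gamma$ has finite index in $\mathrm O(L)$. This proves (i). Part (ii) holds since $j_\iota(M_2(\ZZ_p))$ preserves $H_p$.

Since $\iota(W)$ is a direct summand of $L$, the ring $\calO=C^+(\iota(W)_\ell)$ is a direct summand of $C^+(L_\ell)$. So $\calO$ consists of the elements that preserve both $H_\ell$ and $H'_\ell$. The lattice $\Lambda_{\iota,\ell}$ contains a vector of unit norm. Conjugation by this vector fixes $\calO$ pointwise and exchanges the two factors of $C^+(L_\ell)$. This proves (iii).
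\end{proof}

\subsection{The abelian varieties $B_\iota$}

Let $A$ be a principally polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic $0$. Let $M$ be a tensor factor of $A[\ell]$, with a fixed isomorphism $M_2(\FF_\ell)\cong M$. Lift it to a decomposition $T_\ell A=\ZZ_\ell^2\otimes T'$ that is compatible with the Weil pairing.

For a positive $\iota$, the product $A\otimes S_\iota$ is a polarized abelian variety up to isogeny. Let $B_\iota=B_\iota(A,M)$ be the member of this isogeny class with Tate modules
\[
T_\ell B_\iota=H_\ell\otimes T',\qquad T_pB_\iota=T_pA\otimes S_{\iota,p}\quad(p\ne\ell).
\]
These lattices are self-dual, so $B_\iota$ is principally polarized of dimension $g':=gs$. The group $1+\ell\End(T_\ell A)$ lies in $\calO\otimes\End(T')$ and so preserves $T_\ell B_\iota$. Hence $B_\iota$ does not depend on the choice of lift.

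\begin{lemma}\label{L:B}
Suppose that $\End(A)=\ZZ$.
\begin{enumerate}
\item[(i)] If $A$ is defined over $\Qbar$, then $h(B_\iota)\ll h(A)+\log\ell$.
\item[(ii)] The map $\Sigma\to\calA_{g'}(1)$, $\iota\mapsto B_\iota$, has fibers of bounded size.
\item[(iii)] If $B_\iota(A,M)\cong B_{\iota'}(A',M')$, then $A\cong A'$ as polarized abelian varieties.
\end{enumerate}
\end{lemma}
\begin{proof}
The lattice $j_\iota(M_2(\ZZ))H$ lies between $H$ and $\ell^{-1}H$ and has the form $\ZZ^2\otimes S'$. So there is an isogeny $B_\iota\to A^s$ whose kernel is killed by $\ell$. This gives (i).

An isomorphism $B_\iota\cong B_{\iota'}$ comes from an isometry $S_\iota\to S_{\iota'}$. It therefore gives an automorphism of $(H,\psi)$ that carries $j_\iota$ to $j_{\iota'}$. The Kuga--Satake construction attaches to each point of the period domain $\mathcal D^+$ of $L$ a Hodge structure on $H$ polarized by $\psi$. It defines a quasi-finite morphism $\Gamma\backslash\mathcal D^+\to\calA_s(1)$ that does not depend on $\ell$.

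Take a transcendental $\tau$ in the appropriate half-plane and set $\omega:=\tau^2w_1+w_2+\tau w_3$. The Hodge structure at $\iota(\omega)$ is obtained from a fixed one on $\QQ^2$ through $j_\iota$. So $\iota(\omega)$ and $\iota'(\omega)$ lie in the same fiber of this morphism. Since $\tau$ is transcendental, the line $\CC\iota(\omega)$ determines $\iota$ up to sign. This proves (ii).

In (iii), the varieties $A$ and $A'$ are isogenous, and the isomorphism has the form $\phi\otimes u$ for an isogeny $\phi\colon A\to A'$. For each prime $p$, consider the order of those $a\in\End(T_pA)\otimes\QQ_p$ for which $a\otimes1$ preserves $T_pB_\iota$. It is $\End(T_pA)$ if $p\ne\ell$, and $\calO\otimes\End(T')$ if $p=\ell$. In both cases it determines $T_pA$ up to scaling. For $p=\ell$, this is because the $\calO$-stable lattices in $\QQ_\ell^2$ form a ball of radius $1$ in the Bruhat--Tits tree with center $\ZZ_\ell^2$. So $\phi$ is a multiple of an isomorphism. This respects the principal polarizations since $\End(A)=\ZZ$.
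\end{proof}

\section{A zero estimate}\label{S:zero}

In this section we consider a sequence of triples $(\ell,A,M)$ with $\ell\to\infty$. Each $A$ is defined over $\Qbar$ and has Mumford--Tate group $\GSp_{2g}$. We omit the index from the notation and freely pass to subsequences. All constants are independent of the index.

Fix a prime $p\in\{3,5\}$. For $j\ge1$, let $\calA^{(j)}$ be the minimal compactification of $\calA_{g'}(p^j)$. Fix a projective embedding of $\calA^{(j)}$ over $\ZZ[1/p,\zeta_{p^j}]$ by sections of a power of $\lambda$ \cite[Chapter~V]{FC90}. We choose it to be projectively normal over $\Qbar$. Degrees and forms refer to these embeddings.

\subsection{A group action}\label{SS:action}

Fix an embedding $\iota_p\colon W_p\to L_p$ that multiplies the form by $\ell$. By Witt's theorem, all such embeddings are conjugate under $\Spin(L)(\ZZ_p)$. Pass to a subsequence on which $\ell$ is constant modulo squares in $\ZZ_p^\times$. We may then take the $\iota_p$ to be scalar multiples of one another. So the stabilizer $\calG\subseteq\Spin(L)(\QQ_p)$ of $\iota_p$ does not vary, and neither does the decomposition $H_p=\ZZ_p^2\otimes S_p$ defined by $\iota_p$. The group $\calG$ is the spin group of a space of dimension $n-1$, and its $\QQ_p$-rank is at least $2$.

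Consider the pairs $(\iota,u)$, where $\iota$ is a positive $\ell$-embedding over $\ZZ[1/p]$ and $u\in\Spin(L)(\QQ_p)$ satisfies $u\iota_p=\iota$. Let $\tS$ be the set of their orbits under $\Spin(L)(\ZZ[1/p])$. The group $\calG$ acts on $\tS$ on the right. By strong approximation, $\tS/\calG(\ZZ_p)=\Sigma$. The stabilizer of $y=(\iota,u)$ is a cocompact lattice in $\calG$, which we identify with
\[
\Gamma_y:=\Spin(\Lambda_\iota)(\QQ)\cap\Spin(L)(\ZZ[1/p]).
\]
A fixed Haar measure on $\calG$ gives an invariant measure on $\tS$, and $\vol(\tS)\asymp|\Sigma|$.

To $(\iota,u)$ we attach the variety defined like $B_\iota$, but with Tate module $T_pA\otimes uS_p$ at $p$. The element $u$ and a fixed symplectic basis of $T_pA$ give it a level $p^\infty$ structure. We obtain a map
\[
\tS\to\varprojlim_j\calA_{g'}(p^j)(\Qbar)
\]
that is equivariant for a fixed homomorphism $\calG\to\Sp_{2g'}(\QQ_p)$. Let $\Sigma_j$ be the image of $\tS$ in $\calA^{(j)}$. Its points are varieties $B_\iota$ with level structure. By Lemma~\ref{L:B}(ii), the fibers of $\tS\to\Sigma_j$ have measure $\asymp1$ for fixed $j$. We say that $y\in\tS$ lies on a subset of $\calA^{(j)}$ if its image does.

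\begin{prop}\label{P:zero}
Let $\theta>0$ and suppose that $g'(g'+1)/2>10n/\theta$. After passing to a subsequence, there are a fixed $j$ and subsets of $\Sigma_j$ of cardinality $\gg|\Sigma|$ that impose independent conditions on the forms of some degree at most $\ell^\theta$.
\end{prop}

The hypothesis holds for all large $n$, since $g'$ grows exponentially with $n$.

\subsection{Subvarieties with a symmetric point}

Set $V:=H_1(A(\CC),\QQ)$. Write $\mathfrak H(\cdot)$ for the Siegel space of a symplectic space. Near $y=(\iota,u)$, each $\calA^{(j)}$ is uniformized by $\mathfrak H(V\otimes S_\iota)$. The point $y$ corresponds to $z:=J_A\otimes1$, where $J_A$ is the complex structure of $A$. The group $\Gamma_y$ acts through $S_\iota$ and fixes $z$, so it acts on analytic germs at $y$.

Let $C\subseteq\calA^{(j)}$ be closed and irreducible. We call $y$ a \defi{symmetric point} of $C$ if some branch of $C$ at $y$ is stable under a finite index subgroup of $\Gamma_y$.

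\begin{lemma}\label{L:Lie}
Let $\mathfrak m\subseteq\mathfrak{sp}(V\otimes S_\iota)$ be a Lie subalgebra normalized by $\Sp(V)\times\Spin(\Lambda_\iota)$. Then $\mathfrak m$ equals $\mathfrak{sp}(V\otimes S_\iota)$ or lies in $\mathfrak{sp}(V)\otimes1+1\otimes\mathfrak{so}(S_\iota)$.
\end{lemma}
\begin{proof}
Write $\End(V)=\QQ\oplus R_1\oplus R_2$, where $R_1=\mathfrak{sp}(V)$ and $R_2$ is the space of self-adjoint elements of trace $0$. The summands are absolutely irreducible and pairwise non-isomorphic under $\Sp(V)$. So
\[
\mathfrak m=(1\otimes P_0)\oplus(R_1\otimes P_1)\oplus(R_2\otimes P_2),
\]
where $P_1\subseteq\End(S_\iota)$ consists of symmetric elements and $P_0,P_2$ of skew ones. With braces denoting anticommutators, we have
\[
2[a\otimes x,\,b\otimes x']=[a,b]\otimes\{x,x'\}+\{a,b\}\otimes[x,x'].
\]
Fix $i,i'\in\{1,2\}$ and take general $a\in R_i$ and $b\in R_{i'}$. One of $[a,b]$ and $\{a,b\}$ is a nonzero element of $R_1$. The other is self-adjoint and, since $g\ge3$, not scalar. It follows that $P:=P_1\oplus P_2$ is closed under commutators and anticommutators, and hence under multiplication.

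The algebra $P$ is stable under a positive involution, so it is semisimple. It is normalized by the connected group $\Spin(\Lambda_\iota)$, so the central idempotents of $P_\CC$ are scalars. Hence $P_\CC$ is $0$ or a simple unital subalgebra. An irreducible representation of a simple Lie algebra is not a tensor product of two nontrivial representations. So $P\subseteq\QQ$ or $P=\End(S_\iota)$. In the second case, the scalar part of $\{a,b\}$ shows that $P_0=\mathfrak{so}(S_\iota)$.
\end{proof}

\begin{lemma}\label{L:symmetric}
Fix $j$. If $C\subsetneq\calA^{(j)}$ is closed and irreducible, then the symmetric points of $C$ have $O(\deg C)$ images in $\Sigma_j$.
\end{lemma}
\begin{proof}
Let $y=(\iota,u)$ be a symmetric point. Let $\widetilde C\subseteq\mathfrak H(V\otimes S_\iota)$ be the irreducible analytic component of the preimage of $C$ that contains the stable branch. It is stable under a finite index subgroup $\Gamma'\subseteq\Gamma_y$. By Borel's density theorem, $\Gamma'$ is Zariski dense in $\Spin(\Lambda_\iota)$. So it is dense in the compact group $\Spin(\Lambda_\iota)(\RR)$, and this group also preserves $\widetilde C$.

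Let $\Pi$ be the stabilizer of $\widetilde C$ in the arithmetic group of $\calA^{(j)}$. Let $\mathbf G$ be the identity component of its Zariski closure. By Deligne and Andr\'e \cite{And92}, $\mathbf G$ is normal in the generic Mumford--Tate group of $\widetilde C$. Moreover, $\widetilde C\subseteq\mathbf G(\RR)^+z$ \cite[\S3]{Moo98}. The generic Mumford--Tate group contains that of $z$, so $\Sp(V)$ normalizes $\mathbf G$. The elements of $\Gamma'$ are rational and preserve $\widetilde C$, so they commensurate $\Pi$. Hence $\Spin(\Lambda_\iota)$ also normalizes $\mathbf G$.

Suppose that $\mathbf G=\Sp(V\otimes S_\iota)$. The stabilizer of $\widetilde C$ in $\mathbf G(\RR)$ has a nonzero Lie algebra that is normalized by $\Pi$, and so this stabilizer is all of $\mathbf G(\RR)$. This contradicts $C\ne\calA^{(j)}$. By Lemma~\ref{L:Lie}, we conclude that $\widetilde C\subseteq\mathfrak H(V)\otimes1$.

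The inclusion of $\mathfrak H(V)\otimes1$ induces a finite morphism from the minimal compactification of $\calA_g(p^j\ell)$ to $\calA^{(j)}$. It is given by the construction of \S\ref{S:construction}, and it pulls $\lambda$ back to $\lambda^s$. We have shown that $C$ is the image of an irreducible subvariety $C_y$ that contains a point lying over both $y$ and the moduli point $[A]\in\calA_g(1)$.

The generic abelian variety over $C_y$ has endomorphism ring $\ZZ$, since $A$ does. By Lemma~\ref{L:B}(iii), the forgetful map $C_y\dashrightarrow\calA_g(1)$ factors through a rational map $\pi\colon C\dashrightarrow\calA_g(1)$, and $\pi$ is the same for all symmetric points $y$. On the normalization of $C$, the map $\pi$ is a finite morphism to the minimal compactification, and $\pi^*\lambda^s$ is numerically equivalent to $\lambda$. Each symmetric point of $C$ is the image of a point of $\pi^{-1}([A])$. Intersecting with $\dim C$ general hyperplanes through $[A]$ gives $|\pi^{-1}([A])|\ll\deg C$.
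\end{proof}

\subsection{Two tools}

Let $Y\subseteq\PP^r$ be reduced of pure dimension $k$, with Hilbert function $H_Y$. Suppose that $Y$ is a union of irreducible components of a set cut out by forms of degree at most $\delta$. Set $\nu_0:=(r-k)(\delta-1)$. For $\nu>\nu_0$, we have
\begin{equation}\label{E:CP}
\binom{\nu-\nu_0+k}{k}\deg Y\ \le\ H_Y(\nu)\ \le\ \binom{\nu+k}{k}\deg Y .
\end{equation}
The upper bound is due to Chardin \cite{Cha89} and the lower bound to Chardin and Philippon \cite{CP99}; see also \cite{AV12}.

We also need the uniform decay of matrix coefficients in higher rank \cite[Theorem~1.1]{Oh02}. Let $\calG_0\subseteq\calG$ be a compact open subgroup and let $\rho>0$. There is a compact subset of $\calG$ outside of which
\begin{equation}\label{E:Oh}
|\langle\gamma f,f\rangle|\le\tfrac{\rho}{8}\,\|f\|^2
\end{equation}
holds for every $\calG_0$-fixed vector $f$ in every unitary representation of $\calG$ with no nonzero invariant vector.

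\subsection{Proof of Proposition~\ref{P:zero}}

Call a sequence of subsets of $\tS$ \defi{large} if their measure is $\gg\vol(\tS)$, and \defi{negligible} if it is $o(\vol(\tS))$. The words ``almost all'' allow a negligible set of exceptions.

Let $\mathrm P(\alpha,k)$ be the following assertion.
\begin{quote}
For some fixed $j$ and some subsequence, there are closed sets $Z\subseteq\calA^{(j)}$, cut out by forms of degree $O(\ell^\alpha)$, such that the set $\Omega$ of points $y\in\tS$ lying on $Z$ with $\dim_yZ\le k$ is large.
\end{quote}
Taking $Z=\calA^{(1)}$ shows that $\mathrm P(\theta/2,\,g'(g'+1)/2)$ holds. If $\mathrm P(\alpha,0)$ holds for some $\alpha<\theta$, then the proposition follows from \eqref{E:CP} with $k=0$. So it suffices to prove that
\[
\mathrm P(\alpha,k)\ \Longrightarrow\ \mathrm P(\alpha',k-1)\qquad\text{for }\theta/2\le\alpha<\alpha'<\theta\text{ and }k\ge1 .
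\]

Suppose that $\mathrm P(\alpha,k)$ holds with data $Z$ and $\Omega$, and that $\mathrm P(\alpha',k-1)$ fails. We also write $Z$ for the preimage of $Z$ at any fixed higher level. The maps in the tower, and those induced by a fixed element of $\calG$, are finite, \'etale away from the boundary, and preserve $\lambda$. So pulling back by them changes degrees of equations and of subvarieties by bounded factors. The failure of $\mathrm P(\alpha',k-1)$ has the following consequence.
\begin{itemize}
\item[$(*)$] If $Z'\subseteq Z$ is cut out in degree $O(\ell^{\alpha'})$ at a fixed level, then almost all points of $\Omega$ on $Z'$ lie on a $k$-dimensional component of $Z$ that is contained in $Z'$.
\end{itemize}

A \defi{system} is a union of $k$-dimensional components of $Z$ at a fixed level, given along a subsequence. It is \defi{thick} if a large subset of $\Omega$ lies on it. Set $\nu:=\lceil\ell^{\alpha'}\rceil$ and $\eta:=\ell^{\alpha-\alpha'}$. For a closed set $E\subseteq Z$, let $E^\sharp$ be the intersection of $Z$ with all hypersurfaces of degree $\nu$ containing $E$. Let $E^\flat$ be the largest system contained in $E^\sharp$.

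By $(*)$, almost all points of $\Omega$ on $E$ lie on $E^\flat$. We also have $H_{E^\flat}(\nu)\le H_E(\nu)$, so \eqref{E:CP} gives
\begin{align}
\deg E^\flat&\ll|E|/\nu^k&&\text{if $E$ is finite,}\label{E:finite}\\
0\le\deg E^\flat-\deg E&\ll\eta\deg E&&\text{if $E$ is a system.}\label{E:system}
\end{align}
Taking $E$ to be the image of $\Omega$ shows that thick systems exist and that $\nu^k\ll|\Sigma|\ll\ell^{5n}$. Hence
\begin{equation}\label{E:proper}
k\le10n/\theta<\dim\calA^{(j)}.
\end{equation}

Let $e$ be the infimum of $\limsup(\log\deg Y/\log\ell)$ over all thick systems $Y$. Choose a thick $Y$ for which this quantity is less than $e+\alpha'-\alpha$. Pass to its subsequence, and let $j$ now denote its level. By the definition of $e$:
\begin{itemize}
\item[$(**)$] The points of $\Omega$ on a system of degree $O(\eta\deg Y)$ form a negligible set.
\end{itemize}
Let $\Omega_1$ be the large set of points of $\Omega$ that lie on $Y$. For $y\in\Omega_1$, let $Y_y$ be the analytic germ of $Y$ at $y$.

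\medskip\noindent\emph{Step 1. At any fixed level, almost all $y\in\Omega_1$ lie on just one component of the preimage of $Y$.}

Suppose that this fails along a subsequence. Assign the components at random to two systems $Y_1$ and $Y_2$. For some assignment, a large subset of $\Omega$ lies on both. Apply $(*)$ to $Y_1^\sharp\cap Y_2^\sharp$. It shows that the common components of $Y_1^\flat$ and $Y_2^\flat$ form a thick system. Since $Y_1$ and $Y_2$ have no common component, this system has degree $O(\eta\deg Y)$ by \eqref{E:system}. This contradicts $(**)$.

\medskip\noindent\emph{Step 2. Fix $\gamma\in\calG$. For almost all $y\in\Omega_1\cap\Omega_1\gamma^{-1}$, the element $\gamma$ carries $Y_y$ to $Y_{y\gamma}$.}

For a large fixed $j'$, we have two maps $\pi_1,\pi_\gamma\colon\calA^{(j')}\to\calA^{(j)}$, namely the projection and the map induced by $\gamma$. Apply $(*)$ to $\pi_1^{-1}Y^\sharp\cap\pi_\gamma^{-1}Y^\sharp$. Almost every $y$ in question lies on an irreducible $C$ of dimension $k$ such that $\pi_1(C)$ and $\pi_\gamma(C)$ are contained in $Y^\sharp$. Since $y$ and $y\gamma$ are in $\Omega$, both images are components of $Y^\flat$. By \eqref{E:system} and $(**)$, both are components of $Y$ for almost all $y$.

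Each of the covers $\pi_1$ and $\pi_\gamma$ is dominated by a projection from a fixed higher level. So by Step~1, for almost all $y$, the variety $C$ is the only component through $y$ of $\pi_1^{-1}Y$, and also of $\pi_\gamma^{-1}Y$. These two sets then have the same germ at $y$.

\medskip\noindent\emph{Step 3. A large set of $y\in\Omega_1$ are symmetric points of every component of $Y$ on which they lie.}

The group $\calG$ acts on the pairs consisting of a point of $\tS$ and a germ at that point. Let $\mathcal X$ be the union of the orbits that meet
\[
\mathcal F:=\{(y,Y_y):y\in\Omega_1\}.
\]
It is a finite union of quotients of $\calG$ by discrete subgroups, and we give it the Haar measure. Let $f\in L^2(\mathcal X)$ be the characteristic function of $\mathcal F$. Then $\|f\|^2=\vol(\Omega_1)$, and $f$ is fixed by a compact open subgroup that depends only on $j$.

Choose a constant $\rho>0$ with $\vol(\Omega_1)\ge\rho\vol(\tS)$. Fix $R\ge2/\rho$ elements $\gamma_1,\dots,\gamma_R\in\calG$ such that \eqref{E:Oh} applies to $\gamma_a\gamma_b^{-1}$ whenever $a\ne b$. By the Cauchy--Schwarz inequality,
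\[
\sum_{a,b}\vol(\Omega_1\gamma_a\cap\Omega_1\gamma_b)\ge R^2\rho\vol(\Omega_1).
\]
The diagonal terms contribute at most half of the right side. So some $\gamma=\gamma_a\gamma_b^{-1}$ with $a\ne b$ satisfies $\vol(\Omega_1\cap\Omega_1\gamma^{-1})\ge\frac\rho2\vol(\Omega_1)$. By Step~2, we have $\langle\gamma f,f\rangle\ge\frac\rho4\|f\|^2$ for large $\ell$.

Let $f_0$ be the projection of $f$ to the $\calG$-invariant vectors. Applying \eqref{E:Oh} to $f-f_0$ gives $\|f_0\|^2\ge\frac\rho8\|f\|^2$. Invariant vectors are supported on the orbits of finite volume. So the set $\Omega_2$ of $y\in\Omega_1$ for which the orbit of $(y,Y_y)$ has finite volume is large. For such $y$, a finite index subgroup of $\Gamma_y$ preserves $Y_y$. A further finite index subgroup preserves each of its branches.

\medskip\noindent\emph{Step 4. The contradiction.}

Let $E\subseteq\Sigma_j$ be the image of $\Omega_2$. Since $E\subseteq Y$, we have $E^\flat\subseteq Y^\flat$. By \eqref{E:system} and $(**)$, almost all points of $\Omega_2$ lie on a common component of $E^\flat$ and $Y$. They are symmetric points of that component, which is a proper subvariety by \eqref{E:proper}. Lemma~\ref{L:symmetric} and \eqref{E:finite} now give
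\[
|\Sigma|\ll\deg E^\flat\ll|\Sigma|/\nu^k .
\]
This is impossible since $k\ge1$ and $\nu\to\infty$. \qed

\section{Periods at a place of bad reduction}\label{S:local}

\subsection{Cusp classes}

The idempotents $\xi\xi'$ and $\xi'\xi$ split $H$ as a sum $H_1\oplus H_2$ of Lagrangian sublattices. For $x\in L^0$, the element $\xi x$ kills $H_1$ and maps $H_2$ to $H_1$. Define an integral symmetric form on $H_2$ by
\[
\beta_x(u,u'):=\psi(\xi x\cdot u,\,u').
\]
It is linear in $x$. It is nondegenerate for every real $x$ with $Q(x)\ne0$, since $(\xi'x)(\xi x)=-Q(x)\,\xi'\xi$.

By Eichler's criterion \cite[Proposition~3.3]{GHS09}, $\Gamma$ acts transitively on the primitive isotropic vectors of $L$. So each element of $\Sigma$ has a representative $\iota=\iota_{a,b}$ with
\[
\iota(w_1)=\xi,\qquad\iota(w_2)\in b+\ell\xi'+\ZZ\xi,\qquad\iota(w_3)\in a+\ZZ\xi
\]
for some $a,b\in L^0$. A pair $(a,b)$ arises from an $\ell$-embedding, which is then unique, exactly when
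\[
Q(a)=-\ell,\qquad Q(b)\equiv(a,b)\equiv0\pmod\ell,
\]
and $a$ and $b$ are linearly independent modulo $\ell$.

We have $j_\iota(E_{22})=\xi'\xi-\xi b/\ell$ and $j_\iota(E_{12})=\xi a/\ell$. Let $e_1,e_2$ be the standard basis of $\QQ^2$. We may thus identify $S_\iota$ with $H_2\otimes\QQ$ in such a way that
\begin{equation}\label{E:coordinates}
e_2\otimes u=u-\ell^{-1}\xi b\cdot u,\qquad e_1\otimes u=\ell^{-1}\xi a\cdot u,\qquad\beta_\iota=\beta_a/\ell .
\end{equation}
In particular, whether $\iota_{a,b}$ is positive depends only on $a$, and it is positive for one of $\pm a$.

Two elements of $\Sigma$ are in the same \defi{cusp class} if they have representatives with the same $a$. This is an equivalence relation, since the stabilizer of $\xi$ in $\Gamma$ permutes the families $\{\iota_{a,b}\}_b$.

\begin{lemma}\label{L:classes}
The set $\Sigma$ is nonempty, and each cusp class has $\gg\ell^{n-2}$ elements.
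\end{lemma}
\begin{proof}
The lattice $L^0$ represents $-\ell$. Given $a$, there are $\gg\ell^{n-2}$ admissible $b$ modulo $\ell$. Suppose that an element of $\Gamma$ carries $\iota_{a,b}$ to $\iota_{a,b'}$. It induces an isometry of $L^0=\xi^\perp/\ZZ\xi$ that fixes $a$ and sends $b$ to $b'$ modulo $\ell$. Since $a^\perp$ is definite, the number of isometries fixing $a$ is bounded in terms of $n$.
\end{proof}

\begin{lemma}\label{L:count}
Let $a\in L^0$ satisfy $Q(a)=-\ell$. Let $\mathcal C$ be the component of $\{Q<0\}\subseteq L^0_\RR$ that contains $a$. Fix $j$. For $t\ge1$, there are $O(t^n\ell^{n/2})$ linear forms $\chi\colon L^0\to p^{-j}\ZZ$ that are nonnegative on $\mathcal C$ and satisfy $\chi(a)\le t\ell$.
\end{lemma}
\begin{proof}
Write $\chi=(x,\cdot)$. Then $x\in p^{-j}L^0$ and $Q(x)\le0$. The form $Q_a(x):=Q(x)+(x,a)^2/(2\ell)$ is positive definite, and our $x$ satisfies $Q_a(x)\le t^2\ell/2$.

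The dual of $L^0$ with respect to $Q_a$ is its image under the reflection in $a$. So $L^0$ is isometric to its dual and has covolume $1$. Its first minimum is $\gg\ell^{-1/2}$, since $2\ell Q_a$ takes integer values. By transference, its last minimum is $\ll\ell^{1/2}$. The number of lattice points in a ball of radius $\gg\ell^{1/2}$ is therefore at most a constant times the volume of the ball.
\end{proof}

\subsection{The periods of $B_\iota$}

Let $A/K$ and $M$ be as in Theorem~\ref{T:height}. Take $v\in\calS(A,M)$ and any embedding of $\Kbar$ in $\CC_v$ over $v$. Normalize $\ord_v$ so that a uniformizer of $K_v$ has valuation $1$. Since $\Gal_K$ normalizes $M$, the operator $N_v$ for this embedding is a nonzero nilpotent element of $M$. So it has rank $g$. Hence $A$ has totally toric reduction, and $m:=m_v$ is nondegenerate modulo $\ell$.

With $X:=X_v$, we thus have $A(\CC_v)=\Hom(X,\CC_v^\times)/X$. Here $X$ is embedded by a symmetric pairing $\mathbf q\colon X\times X\to\CC_v^\times$ with $\ord_v\mathbf q=m$. We make two choices. First, we extend $\mathbf q$ to a symmetric pairing on $X_\QQ$, and write $\mathbf q(x,x')^r:=\mathbf q(rx,x')$ for $r\in\QQ$. Second, we choose an isomorphism $r\mapsto\zeta^r$ from $\QQ/\ZZ$ to the roots of unity. These choices identify the adelic Tate module of $A$ with $(X^\vee\oplus X)\otimes\widehat\ZZ$.

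Identify $X^\vee_\QQ\oplus X_\QQ$ with $\QQ^2\otimes X_\QQ$ by $e_1\otimes x=(m(x,\cdot),0)$ and $e_2\otimes x=(0,x)$. Then $T_\ell A=\ZZ_\ell^2\otimes X_\ell$, and so we get an embedding $M_2(\FF_\ell)\to\End(A[\ell])$.

\begin{lemma}\label{L:choices}
The two choices can be made so that this embedding and the fixed isomorphism $M_2(\FF_\ell)\cong M$ differ by conjugation by an element of $\SL_2(\ZZ)$.
\end{lemma}
\begin{proof}
Conjugate the fixed isomorphism so that $N_v$ is a multiple of $E_{12}$. Then the image of $E_{11}$ is $X^\vee/\ell X^\vee$, and the image of $E_{22}$ is a Lagrangian complement. Changing the extension of $\mathbf q$ changes the summand $X/\ell X$ by an arbitrary symmetric form. So we can make this summand equal to the image of $E_{22}$. The two embeddings now agree on $E_{11}$ and $E_{22}$, and they agree on $E_{12}$ up to a unit. Changing $\zeta$ removes the unit.
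\end{proof}

Conjugating the isomorphism $M_2(\FF_\ell)\cong M$ by an element of $\SL_2(\ZZ)=\Spin(W)(\ZZ)$ only relabels the varieties $B_\iota$: it composes each $\iota$ with an isometry of $W$. For the rest of \S\ref{S:local}, we may therefore assume that the two embeddings agree.

\begin{lemma}\label{L:periods}
Let $\iota=\iota_{a,b}$. Over $\CC_v$, the variety $B_\iota$ has totally toric reduction, with character group $\mathbf X:=H_2\otimes X$ and period pairing
\[
\mathbf q_{a,b}(u\otimes x,\,u'\otimes x')=\mathbf q(x,x')^{\beta_a(u,u')/\ell}\cdot\zeta^{\,\beta_b(u,u')\,m(x,x')/\ell}.
\]
\end{lemma}
\begin{proof}
Let $X^*\subseteq X_\QQ$ be the dual of $X$ with respect to $m$. Consider the lattice
\[
(H_1\otimes X^*)\oplus(H_2\otimes X)\ \subseteq\ H_\QQ\otimes X_\QQ=(X_\QQ^\vee\oplus X_\QQ)\otimes S_\iota .
\]
Its completion at $\ell$ is $H_\ell\otimes X_\ell=T_\ell B_\iota$. At a prime $r\ne\ell$, \eqref{E:coordinates} gives $S_{\iota,r}=H_{2,r}$ and $e_1\otimes S_{\iota,r}=H_{1,r}$. Since $X\subseteq X^*$, the completion at $r$ is $T_rA\otimes S_{\iota,r}=T_rB_\iota$.

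So this lattice defines $B_\iota$. Its first summand is the cocharacter group of the uniformizing torus, and its second summand gives the periods. By \eqref{E:coordinates},
\[
u\otimes x=e_2\otimes u\otimes x+(\ell^{-1}\xi b\cdot u)\otimes x.
\]
Evaluate this period on the character $u'\otimes x'$. The first term contributes $\mathbf q(x,x')^{\beta_\iota(u,u')}$. The second term is a rational cocharacter, and it contributes the stated root of unity.
\end{proof}

Within a cusp class, the periods thus move only in the $n$ directions given by $b$. This is the source of the next estimate.

\begin{prop}\label{P:local}
Suppose that $v\nmid p$. Fix $j$ and set $t:=\ell^{1/2-3/n}$. Scale the homogeneous coordinates of each point of $\Sigma_j$ so that their minimal valuation is $0$. For distinct points $y_1,\dots,y_D\in\Sigma_j$ and monomials $F_1,\dots,F_D$ of a common degree, we have
\[
\ord_v\det\big(F_i(y_{i'})\big)\ge t\,\big(D-O(|\Sigma|/\ell)\big).
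\]
\end{prop}
\begin{proof}
The coordinates are modular forms that generate a power of $\lambda$ over $\ZZ[1/p,\zeta_{p^j}]$. So, up to a unit, our scaling amounts to evaluating them on the canonical differential of the uniformizing torus.

Choose a vector $a$ for each cusp class. Write the variety underlying each $y\in\Sigma_j$ as $B_\iota$ with $\iota=\iota_{a,b}$. The formula of Lemma~\ref{L:periods} extends $\mathbf q_{a,b}$ to $\mathbf X_\QQ$. Together with a fixed basis of $\mathbf X$, it therefore gives a standard level $p^j$ structure on $B_\iota$. The level structure of $y$ differs from this one by an element of $\GSp_{2g'}(\ZZ/p^j\ZZ)$. Partition $\Sigma_j$ according to this element and $a$. By Lemma~\ref{L:classes}, there are $O(|\Sigma|/\ell^{n-2})$ parts.

On each part, a monomial $F$ is given by a single Fourier expansion \cite[Chapter~V]{FC90}:
\[
F(y)=\sum_Tc_T(F)\,\mathbf q_{a,b}(T),\qquad\ord_vc_T(F)\ge0 .
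\]
Here $T$ runs over the positive semidefinite elements of $p^{-j}\Sym^2\mathbf X$. Define $\chi_T\colon L^0\to p^{-j}\ZZ$ by $\chi_T(x):=(\beta_x\otimes m)(T)$. The form $\beta_x$ is nondegenerate on the connected cone $\mathcal C$ and is positive definite at $a$. So it is positive definite throughout $\mathcal C$, and $\chi_T\ge0$ on $\mathcal C$.

By Lemma~\ref{L:periods}, the number $\mathbf q_{a,b}(T)$ has valuation $\chi_T(a)/\ell$. It depends on $b$ only through the factor $\zeta^{\chi_T(b)/\ell}$. Collecting terms, we get
\[
F(y)=\sum_\chi C_\chi(F)\,\zeta^{\chi(b)/\ell},\qquad\ord_vC_\chi(F)\ge\chi(a)/\ell,
\]
where $C_\chi(F)$ is the same for all $y$ in the part. By Lemma~\ref{L:count}, only $O(t^n\ell^{n/2})=O(\ell^{n-3})$ of the forms $\chi$ have $\chi(a)/\ell<t$.

Summing over the parts, our matrix is an integral matrix of rank $O(|\Sigma|/\ell)$ plus a matrix whose entries have valuation at least $t$. The proposition follows by expanding the determinant.
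\end{proof}

\section{Proof of Theorem~\ref{T:height}}\label{S:end}

Suppose that the theorem fails for some $g\ge3$ and $\varepsilon>0$. Then there is a sequence of counterexamples $(\ell,A/K,M)$ with $\ell\to\infty$. No place divides both $3$ and $5$. So, after passing to a subsequence, there is a prime $p\in\{3,5\}$ such that
\begin{equation}\label{E:counter}
\sigma:=\frac1{[K:\QQ]}\sum_{v\in\calS(A,M),\ v\nmid p}\log Nv\ \ge\ \tfrac12\,\ell^{-1/2+\varepsilon}h(A).
\end{equation}

Set $\theta:=\varepsilon/3$. Choose $n\equiv2\pmod8$ so large that $3/n\le\varepsilon/3$ and Proposition~\ref{P:zero} applies. After passing to a further subsequence, we obtain a fixed level $j$ and points $y_1,\dots,y_D\in\Sigma_j$ with $D\asymp|\Sigma|$. We also obtain monomials $F_1,\dots,F_D$ of a degree $\nu\le\ell^\theta$ such that
\[
\det\big(F_i(y_{i'})\big)\ne0 .
\]

Work over a finite extension of $K$ that contains homogeneous coordinates for all the $y_i$. At a place $w$ of this field, compare the absolute value of the determinant with $\prod_i\|y_i\|_w^\nu$, where $\|\cdot\|_w$ is the sup norm. The ratio is at most $D!$ if $w$ is archimedean, and at most $1$ otherwise. If $w$ lies over a place $v$ in the sum \eqref{E:counter} and $\ell$ is large, then Proposition~\ref{P:local} bounds the ratio by $|\pi_v|_w^{tD/2}$, where $\pi_v$ is a uniformizer of $K_v$. The product formula gives
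\[
\tfrac12\,tD\,\sigma\le\nu\sum_{i=1}^Dh(y_i)+\log D!,
\]
where $h(y_i)$ is the absolute Weil height.

By Faltings' comparison of heights \cite{Fal83} and Lemma~\ref{L:B}(i), we have $h(y_i)\ll h(A)+\log\ell$. We also have $\log D\ll\log\ell$ by Lemma~\ref{L:lattices}(i). Therefore
\[
\sigma\ll\ell^{\theta-1/2+3/n}\big(h(A)+\log\ell\big)\ll\ell^{-1/2+2\varepsilon/3}(\log\ell)\,h(A).
\]
This contradicts \eqref{E:counter} for large $\ell$. \qed

\end{document}
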